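\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\allowdisplaybreaks

\begin{document}

\title[Vlasov--Navier--Stokes from rigid spheres]{The Vlasov--Navier--Stokes System as a Limit of Rigid Spheres in a Viscous Fluid}
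\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the three-dimensional Vlasov--Navier--Stokes system, with or without a Fokker--Planck term, from $N$ rigid no-slip spheres of radius $1/N$ in an incompressible Navier--Stokes fluid. The spheres feel independent random forces, whose intensity may tend to zero more slowly than $1/\log N$. Spheres that nearly touch are removed, and we prove that this happens to a vanishing fraction of them. For large, non-monokinetic data and on every finite time interval, the microscopic state approaches the set of finite-energy weak solutions. Propagation of chaos holds as long as a solution with Lipschitz fluid velocity exists. The proof combines an entropy bound supplied by the viscous dissipation with a density bound for supercritical drifts of constant divergence in velocity.
\end{abstract}

\maketitle

\section{Introduction}

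A dilute spray on the torus $\T^3=(\R/\mathbb Z)^3$ is commonly described by the system
\begin{equation}\label{VNS}
\left\{\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+\gamma\dv_v\big((u-v)f\big)=\sigma\Delta_vf,\\
&\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=\gamma\int_{\R^3}(v-u)f\dd v,\qquad \dv u=0.
\end{aligned}\right.
\end{equation}
Here $f(t,x,v)$ is the particle distribution, $u(t,x)$ is the fluid velocity, $\gamma=6\pi$ and $\sigma\ge0$. For $\sigma=0$ this is the Vlasov--Navier--Stokes system. Our goal is to obtain \eqref{VNS} from the motion of rigid bodies in a viscous fluid, without building the drag law into the microscopic model.

A sphere of radius $r$ and velocity $V$ feels the Stokes drag $6\pi r(u-V)$, so \eqref{VNS} is expected for $N$ spheres of radius and mass $1/N$. This law only applies to a sphere that is far from the others, so one has to show that the dynamics does not create clusters. The available bound is the energy, which places $u$ in $L^2_tL^6_x$. Under the kinetic scaling $b_\lambda(t,x)=\lambda b(\lambda^2t,\lambda^3x)$ of a drift on $\R\times\R^3$,
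\[
\|b_\lambda\|_{L^q_tL^p_x}=\lambda^{1-9/p-2/q}\|b\|_{L^q_tL^p_x},
\]
and the exponent equals $-3/2$ for $(q,p)=(2,6)$. The fluid velocity is thus a supercritical drift, and concentration cannot be excluded by perturbation.

\subsection{Background and motivation}

Global weak solutions of \eqref{VNS} were constructed in \cite{BDGM,CKL}, following \cite{Ham}. A formal derivation from kinetic theory is given in \cite{BDGR}. The rigorous derivation from a fluid--solid system is a well-known open problem.

When the positions and velocities of the spheres are prescribed, the friction term in the fluid equation is obtained by homogenization \cite{All,DGR,Hil}; see \cite{FNN} for the time-dependent equations around fixed obstacles. These works assume that the spheres are well distributed. For inertial spheres in a steady Stokes flow, H\"ofer and Schubert \cite{HS} obtained a perturbative derivation at very small inertia. H\"ofer, Mecherbet and Schubert \cite{HMS} treated inertia of order one for monokinetic data and short times. Flandoli, Leocata and Ricci \cite{FLR} derived the system with $\sigma>0$ from noisy particles coupled to a Navier--Stokes fluid through a postulated, mollified drag. To our knowledge, \eqref{VNS} has not been derived from a model with no-slip boundaries. The recent cutoff-free results for noisy Coulomb particles \cite{FW,JW} rest on a hierarchy for pair forces, which is not available here.

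Chen and Ren \cite{CR} observed that a drift which is divergence-free in $v$ cancels from the energy estimate of a kinetic Fokker--Planck equation, so that boundedness survives beyond the scaling threshold. The class $L^2_tL^6_x$ lies outside the range of their local theorem. We need only a related global bound, familiar in spray models as a maximum principle \cite{Ham,BDGM}. Since $\dv_v(b(t,x)-v)$ is constant, the density is bounded independently of the size of $b$ and of the noise.

The work lies in bringing this principle down to the spheres, whose drift is not a function of $(t,x,v)$. We first show that the viscous dissipation bounds the entropy of suitably corrected trajectories relative to independent ones. This keeps most spheres apart. Those spheres then obey Stokes' law in a field that belongs to a deterministic family of $e^{o(N)}$ drifts. Finally we apply the density bound to all these drifts at once. No regularity or stability of the microscopic fluid is needed. Transferring superexponential estimates through an entropy bound goes back to \cite{GPV}; see \cite{Lac} for the use of Girsanov's theorem in mean-field limits.

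\subsection{Main result}

Fix $T>0$ and $\kappa\in(0,1]$, and put $r=1/N$. The $i$th sphere is homogeneous, occupies $B_i(t)=B(X_i(t),r)$, and has mass $1/N+|B_i|$. Outside the spheres, $u$ solves the Navier--Stokes equations with unit density and viscosity. The coupling is
\begin{equation}\label{micro}
\begin{aligned}
&u=V_i+\omega_i\times(x-X_i)\ \text{ on }\partial B_i,\qquad \dd X_i=V_i\dd t,\\
&\Big(\frac1N+|B_i|\Big)\dd V_i=\Big(\int_{\partial B_i}(\nabla u+\nabla u^\top-p\,\mathrm{Id})n\dd S\Big)\dd t+\frac{\sqrt{2\sigma_N}}N\dd W_i^h,
\end{aligned}
\end{equation}
and $\omega_i$ is driven by the hydrodynamic torque. The $W_i$ are independent Brownian motions in $\R^3$, and $W_i^h(t)=W_i(t^h)$, where $t^h=h\lfloor t/h\rfloor$ for $h>0$ and $t^0=t$. The step $h=h_N\in[0,N^{-3}]$ is arbitrary, so both white noise and frequent Gaussian kicks are covered.

Weak solutions need not be unique after a contact \cite{Sta}, and we adopt the following convention. When the gap between two spheres is at most $2\kappa r$, both are removed: they lose their excess mass $1/N$, and the balls they occupied are fluid from then on. Thus the removal time $\tau_i$ is the first $t\ge0$ at which $|X_i(t)-X_j(t)|\le2(1+\kappa)r$ for some $j\ne i$ with $\tau_j\ge t$. With $Z_i=(X_i,V_i)$, set
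\[
I(t)=\{i:\tau_i\ge t,\ \tau_i>0\},\qquad \mu^N_t=\frac1N\sum_{i\in I(t)}\delta_{Z_i(t)}.
\]

\noindent{\bf (H)} The $Z_i(0)$ are independent, with a bounded and compactly supported density $f_0$. The initial field $u^N(0)$ is solenoidal, equals $V_i(0)$ on $B_i(0)$ for $i\in I(0)$, and converges in probability in $L^2(\T^3)$ to a deterministic field $u_0$. Moreover,
\[
\sigma_N\to\sigma\in[0,\infty),\qquad \sigma_N\log N\to\infty.
\]

Let $\cS$ be the set of weak solutions of \eqref{VNS} on $[0,T]$ with data $(f_0,u_0)$, in the sense of Definition \ref{def:limit}. We write $d_{\rm BL}$ for the bounded Lipschitz distance.

\begin{theorem}\label{main}
Assume {\bf (H)}, and let $(\mu^N,u^N)$ be given by any weak solutions of the sphere system in the sense of Definition \ref{def:micro}.
\begin{enumerate}
\item[(i)] With probability tending to one, at most $CN/(\sigma_N\log N)$ spheres are removed by time $T$.
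\item[(ii)] In probability,
\[
\inf_{(f,u)\in\cS}\Big(\sup_{t\le T}d_{\rm BL}(\mu^N_t,f_t)+\|u^N-u\|_{L^2((0,T)\times\T^3)}\Big)\longrightarrow0.
\]
\item[(iii)] If $\cS$ contains a solution $(\bar f,\bar u)$ with $\bar u\in L^\infty(0,T;W^{1,\infty})$, then it has no other element. In that case $(\mu^N,u^N)\to(\bar f,\bar u)$ in probability, and for each $k$ and $t$ the joint law of $k$ spheres with randomly chosen labels converges weakly to $\bar f_t^{\otimes k}$.
\end{enumerate}
\end{theorem}

\begin{remark}
The choice $\sigma_N=(\log N)^{-1/2}$ gives the Vlasov--Navier--Stokes system without diffusion. There is no smallness condition and no hypothesis on the configuration at positive times. The proof does use both the noise and the removal rule. It does not cover $\sigma_N=0$, nor a dynamics in which nearly touching spheres remain in the fluid.
\end{remark}

\subsection{Organization of the paper}

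Section \ref{sec2} contains the notions of solution, the Stokes correctors and two lemmas on kinetic diffusions. In Section \ref{sec3} we show that most spheres stay separated and obey the drag law. Section \ref{sec4} passes to the limit and proves weak--strong uniqueness.

\section{Preliminaries}\label{sec2}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and product of $L^2(\T^3)$, and $\|\cdot\|_A$ for the norm of $L^2(A)$. We fix a smooth mollifier $\chi$ supported in the unit ball and set $u_s=\chi_s*u$, where $\chi_s=s^{-3}\chi(\cdot/s)$. The path space is $\cC=C([0,T];\T^3\times\R^3)$. Constants in $\lesssim$ depend only on $T,\kappa,f_0,u_0$ and $\sup_N\sigma_N$, and $N$ is always large. We often drop the index $N$ from $u^N$.

\subsection{Weak solutions}

The field $u$ is extended to the spheres by their rigid motion. Its energy is
\[
\cE(t)=\frac12\|u(t)\|^2+\frac1{2N}\sum_{i\in I(t)}\Big(|V_i|^2+\frac25r^2|\omega_i|^2\Big).
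\]

\begin{definition}\label{def:micro}
Let the $W_i$ be independent Brownian motions for a filtration $(\mathcal F_t)$. A weak solution of the sphere system consists of a solenoidal field $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$, weakly c\`adl\`ag in $L^2$, and of paths $X_i,V_i,\omega_i$ on $[0,\tau_i\wedge T]$. Their values at time $t$ are $\mathcal F_{t^h}$-measurable, and the following hold almost surely.
\begin{enumerate}
\item[(a)] For $i\in I(t)$, $u=V_i+\omega_i\times(x-X_i)$ on $B_i(t)$ and $X_i(t)=X_i(0)+\int_0^tV_i$.
\item[(b)] Suppose that no $\tau_j$ lies in $(s,t)$. Let $\Phi$ be a Lipschitz solenoidal field on $[s,t]\times\T^3$ which equals a time-dependent vector $\Phi_i$ on $B_i$ for each $i\in I(t)$. Then
\begin{equation}\label{weak}
\begin{aligned}
\Big[\langle u,\Phi\rangle+\frac1N\sum_{i\in I(t)}V_i\cdot\Phi_i\Big]_s^t
={}&\int_s^t\Big(\langle u,\partial_t\Phi\rangle+\langle u\otimes u-\nabla u,\nabla\Phi\rangle\Big)\\
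&+\frac1N\sum_{i\in I(t)}\int_{(s,t]}\Big(V_i\cdot\dd\Phi_i+\sqrt{2\sigma_N}\,\Phi_i\cdot\dd W_i^h\Big).
\end{aligned}
\end{equation}
\item[(c)] For every $t$, with $[\,\cdot\,]_t$ the scalar quadratic variation,
\begin{equation}\label{energy}
\cE(t)+\int_0^t\|\nabla u\|^2\le\cE(0)+\frac1N\sum_i\Big(\sqrt{2\sigma_N}\int_0^t\one_{i\in I(s)}V_i(s-)\cdot\dd W_i^h+\sigma_N[W_i^h]_t\Big).
\end{equation}
\end{enumerate}
\end{definition}

\begin{remark}
The torque balance is never used, so we have not imposed it. For $h>0$ the system is deterministic between kicks and removals. Solutions are obtained by restarting at these times the finite-energy weak solutions of \cite{DE,Fei}, chosen measurably. Those constructions are written for bounded domains and apply equally on the torus. A kick adds to $u$ the admissible field that represents the impulse in the kinetic-energy inner product, which gives \eqref{energy}. For $h=0$ the theorem applies to every martingale solution, whose existence we do not discuss.
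\end{remark}

Put $\cE_0=\frac12\|u_0\|^2+\frac12\int|v|^2f_0$.

\begin{definition}\label{def:limit}
A weak solution of \eqref{VNS} is a pair $(f,u)$, where $f$ is a bounded, weakly continuous curve of probability densities and $u\in C_w([0,T];L^2)\cap L^2_tH^1_x$ is solenoidal. It takes the data $(f_0,u_0)$, solves \eqref{VNS} in distributions, and satisfies for all $t$
\begin{equation}\label{limenergy}
\frac12\|u(t)\|^2+\frac12\int|v|^2f_t+\int_0^t\Big(\|\nabla u\|^2+\gamma\int|u-v|^2f\Big)\le\cE_0+3\sigma t.
\end{equation}
\end{definition}

By {\bf (H)}, $\cE(0)\le\cE_0+o(1)$ in probability. Stop the right side of \eqref{energy} when it reaches $\cE_0+3\sigma T+1$. The stopped stochastic term has variance $O(1/N)$, and the last term converges uniformly to $3\sigma t$. Hence there are random variables $\eps_N\to0$ in probability such that
\begin{equation}\label{energy2}
\cE(t)+\int_0^t\|\nabla u\|^2\le\cE_0+3\sigma t+\eps_N,\qquad t\le T.
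\end{equation}
Let $\Omega_N$ be the event on which
\[
\eps_N\le1,\qquad \max_i\sup_{t\le T}|W_i^h-W_i|\le r,\qquad \frac1N\sum_i\sup_{t\le T}|W_i|\le1+\E\sup_{t\le T}|W_1|.
\]
Since $h\le N^{-3}$, we have $\Pp(\Omega_N)\to1$.

\subsection{Stokes correctors}

We use correctors of the kind introduced in \cite{All,DGR}. Let $\ell_0=(1+\kappa)r$. Fix a radial $\eta\in C_c^\infty(B(0,1))$ equal to one near the closed ball of radius $1/(1+\kappa)$. Put $\alpha(s)=1$ for $s\le r$ and $\alpha(s)=\frac{3r}{2s}-\frac{r^3}{2s^3}$ for $s\ge r$. For $\ell_0\le\ell\le1/4$ define a matrix field $w_\ell$ by
\[
w_\ell(y)e=\curl\Big(\eta(y/\ell)\,\alpha(|y|)\,\frac{e\times y}2\Big),\qquad e\in\R^3.
\]
The field $w_\ell e$ is Lipschitz and solenoidal. It equals $e$ on $B(0,r)$, is supported in $B(0,\ell)$, and
\begin{equation}\label{wbound}
N|w_\ell(y)|\lesssim(r+|y|)^{-1},\qquad N|\nabla w_\ell(y)|\lesssim(r+|y|)^{-2}.
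\end{equation}

\begin{lemma}\label{stokes}
Let $u\in H^1(\T^3)$ be solenoidal, and rigid on $B(X,r)$ with value $V$ at $X$. Define $a\in\R^3$ by $a\cdot e=-N\langle\nabla u,\nabla w_\ell(\cdot-X)e\rangle$. Then
\begin{align}
|a|^2&\le(\gamma+Cr/\ell)\,N\|\nabla u\|^2_{B(X,\ell)},\label{st1}\\
|a-\gamma(u_\ell(X)-V)|&\lesssim\ell^{-1/2}\|\nabla u\|_{B(X,\ell)}.\label{st2}
\end{align}
\end{lemma}

\begin{proof}
Take $X=0$ and $|e|=1$. The field $U=\curl(\alpha\,e\times y/2)$ is Stokes' flow of a translating sphere. With $P=\frac{3r}2(e\cdot y)|y|^{-3}\one_{|y|>r}$, it satisfies
\[
-\Delta U+\nabla P=\frac3{2r}\,e\,\delta_{\{|y|=r\}}\quad\text{in }\R^3.
\]
Testing with $U$ gives $\int|\nabla U|^2=\gamma r$. Since $w_\ell e=U$ for $|y|\le\ell/2$, we get $\|\nabla w_\ell e\|^2\le\gamma r+Cr^2/\ell$. The Cauchy--Schwarz inequality gives \eqref{st1}.

Next, $-\Delta(w_\ell e)+\nabla(\eta(y/\ell)P)=\frac3{2r}e\,\delta_{\{|y|=r\}}+g$, where $g$ is supported in $B(0,\ell)$ and $|g|\lesssim r\ell^{-3}$. The left side has zero integral, so $\int g=-\gamma re$. The mean of $u$ on $\{|y|=r\}$ is $V$. Therefore
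\[
\langle\nabla u,\nabla w_\ell e\rangle=\gamma r\,e\cdot(V-u_\ell(0))+\langle g,u-u_\ell(0)\rangle,
\]
and \eqref{st2} follows from Poincar\'e's inequality.
\end{proof}

\subsection{Kinetic diffusions with supercritical drifts}

Let $b(t,x)$ be bounded, Borel, and Lipschitz in $x$ uniformly in $t$. For $\sigma'\ge0$ consider
\begin{equation}\label{sde}
\dd X=V\dd t,\qquad \dd V=\gamma\big(b(t,X)-V\big)\dd t+\sqrt{2\sigma'}\dd W,
\end{equation}
where $Z(0)=(X(0),V(0))$ has density $f_0$ and is independent of $W$. For $\sigma'=\sigma_N$ we denote the law of $Z$ on $\cC$ by $Q_N^b$. The next lemma is where the divergence structure enters.

\begin{lemma}\label{bounded}
Conditionally on $W$, the density of $Z(t)$ is at most $e^{3\gamma t}\|f_0\|_\infty$. If $\sigma'+\|b\|_{L^2_tH^1_x}\le\Lambda$ and $\varrho(t)$ is the density of $X(t)$, then
\[
\sup_{t\le T}\big(\E|V(t)|^3+\|\varrho(t)\|\big)+\E\int_0^T|b(t,X)|^2\dd t\le C(\Lambda).
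\]
In particular, the laws of these processes form a tight family on $\cC$.
\end{lemma}

\begin{proof}
For fixed $W$, the pair $(X,V-\sqrt{2\sigma'}W)$ follows a Lipschitz vector field of divergence $-3\gamma$. This proves the first claim.

Let $f$ be the density of $Z$ and $m_k=\int(1+|v|^2)^{k/2}f\dd v$. Splitting the integral at $|v|=m_3^{1/6}$ and using the bound on $f$ gives $\varrho\lesssim m_3^{1/2}$ and $m_2\lesssim m_3^{5/6}$. By It\^o's formula, $M=\int m_3\dd x$ satisfies
\[
M'\lesssim\int|b|\,m_2\dd x+\sigma'M\lesssim\|b\|_{L^6}M^{5/6}+\sigma'M.
\]
So $M$ and $\|\varrho\|$ are bounded, and $\int\varrho|b|^2\le\|\varrho\|\,\|b\|_{L^4}^2$. The drift of $V$ is then bounded in $L^2(\dd t\dd\Pp)$, which gives tightness.
\end{proof}

\begin{lemma}\label{girsanov}
Let $D=0$ or $D(t,x,v)=\gamma(b(t,x)-v)$, with $b$ deterministic as above. Let the $\beta_i$ be progressively measurable, and let $Z_i^*$ solve
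\[
\dd X_i^*=V_i^*\dd t,\qquad \dd V_i^*=\big(D(t,Z_i^*)+\beta_i\big)\dd t+\sqrt{2\sigma_N}\dd W_i,\qquad Z_i^*(0)=Z_i(0).
\]
Let $Q$ be the law of $Z_1^*$ when $\beta_1=0$. Then for Borel $A\subset\cC^N$ and $\Theta>0$,
\[
\Pp\Big((Z_i^*)_i\in A,\ \sum_i\int_0^T|\beta_i|^2\le\sigma_N\Theta\Big)\le e^{\Theta/4}\,Q^{\otimes N}(A)^{1/2}.
\]
\end{lemma}

\begin{proof}
Switch off the $\beta_i$ when the sum reaches $\sigma_N\Theta$. This does not change the paths on the event in question. Girsanov's theorem gives a measure $\Pp^*$ under which $(Z_i^*)_i$ has law $Q^{\otimes N}$, and $\E^*(\mathrm d\Pp/\mathrm d\Pp^*)^2\le e^{\Theta/2}$. Apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Separation of the spheres and the drag law}\label{sec3}

All pathwise estimates in this section are made on $\Omega_N$. Besides $\ell_0$, we use the parameters
\[
\ell_1=N^{-3/4},\qquad \lambda=N^{-1/50},\qquad K=N^{1/200}.
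\]

\subsection{Momentum balances}

For $k=0,1$ let $\zeta_i^k$ be the first time $t$ at which $|X_i-X_j|\le2\ell_k$ for some $j\ne i$ with $\tau_j\ge t$, capped at $T$. Thus $\zeta_i^1\le\zeta_i^0=\tau_i\wedge T$. The balls $B_i^k=B(X_i,\ell_k)$ with $t<\zeta_i^k$ are disjoint, and each meets only its own sphere. Writing $w=w_{\ell_k}(\cdot-X_i)$, define for $t\le\zeta_i^k$
\[
a_i^k\cdot e=-N\langle\nabla u,\nabla we\rangle,\qquad q_i^k\cdot e=N\langle u,we\rangle,\qquad c_i^k\cdot e=N\langle u,(u-V_i)\cdot\nabla we\rangle.
\]
These quantities are set to zero for $t>\zeta_i^k$, and for all $t$ if $\zeta_i^k=0$. Taking $\Phi=we$ in \eqref{weak} gives, for $t\le\zeta_i^k$,
\begin{equation}\label{balance}\begin{aligned}
V_i(t)&=V_i(0)+\int_0^ta_i^k+\sqrt{2\sigma_N}\,W_i(t)+R_i^k(t),\\
R_i^k(t)&=q_i^k(0)-q_i^k(t)+\int_0^tc_i^k+\sqrt{2\sigma_N}\,(W_i^h-W_i)(t).
\end{aligned}
\end{equation}
The mean of $u$ on $B_i$ is $V_i$, so $\|u-V_i\|_{B_i^0}\lesssim r\|\nabla u\|_{B_i^0}$. With the energy bound this yields
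\begin{equation}\label{local}
\sum_{i\in I(t)}\|u\|_{B_i^0}^2\lesssim r^2(1+\|\nabla u\|^2).
\end{equation}

\begin{lemma}\label{remainders}
For $k=0,1$,
\[
\frac1N\sum_i\int_0^T|a_i^k|^2\lesssim1,\qquad \frac1N\sum_i\sup_{t\le\zeta_i^k}|R_i^k|\lesssim N^{-1/3}.
\]
Moreover,
\begin{equation}\label{fine}
\sum_i\int_0^T|c_i^0|\lesssim1,\qquad \sum_i|q_i^0(0)|^2\lesssim r,\qquad \max_i\int_0^T|q_i^0|\lesssim r^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{st1} and disjointness. By \eqref{wbound}, $|q_i^k|\lesssim\ell_k^{1/2}\|u\|_{B_i^k}$. This gives $|q_i^k|\lesssim N^{-3/8}$ and the second bound in \eqref{fine}. It also gives $|q_i^0|\lesssim r^{3/2}\|u\|_{L^6}$, hence the third. Next,
\[
|c_i^0|\lesssim r^{-2}\|u\|_{B_i^0}\|u-V_i\|_{B_i^0}\lesssim r^{-1}\|u\|_{B_i^0}\|\nabla u\|_{B_i^0},
\]
and \eqref{local} gives the first bound in \eqref{fine}. Finally, by Hardy's inequality on a ball,
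\[
|c_i^1|\lesssim\int_{B_i^1}\frac{|u|^2+|V_i|^2}{|x-X_i|^2}\dd x\lesssim\|\nabla u\|^2_{B_i^1}+\|u\|^2_{L^6(B_i^1)}+\ell_1|V_i|^2.
\]
H\"older's inequality gives $\sum_i\|u\|^2_{L^6(B_i^1)}\le N^{2/3}\|u\|_{L^6}^2$. Hence $\frac1N\sum_i\int|c_i^1|\lesssim N^{-1/3}$, and the bound on $R_i^k$ follows.
\end{proof}

The fluid feels the opposite forces.

\begin{lemma}\label{fluid}
For every smooth solenoidal $\varphi(t,x)$ and every $t\le T$,
\begin{equation}\label{fluideq}
\begin{aligned}
\big[\langle u,\varphi\rangle\big]_0^t={}&\int_0^t\Big(\langle u,\partial_t\varphi\rangle+\langle u\otimes u-\nabla u,\nabla\varphi\rangle-\frac1N\sum_ia_i^0\cdot\varphi(X_i)\Big)\\
&+O\big(r^{1/2}\|\varphi\|_{C^2}\big).
\end{aligned}
\end{equation}
Consequently, if $\varphi$ does not depend on time,
\begin{equation}\label{timereg}
|\langle u(t)-u(s),\varphi\rangle|\lesssim\big(|t-s|^{1/2}+r^{1/2}\big)\|\varphi\|_{C^2}.
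\end{equation}
\end{lemma}

\begin{proof}
Let $\|\varphi\|_{C^2}\le1$ and $y=x-X_i$. The potential $A_i=\int_0^1\theta\,\varphi(t,X_i+\theta y)\times y\dd\theta$ satisfies $\curl A_i=\varphi$. So $\psi_i=\curl(\eta(y/\ell_0)\alpha(|y|)A_i)$ equals $\varphi$ on $B_i$ and is supported in $B_i^0$. Taylor's formula gives
\[
|\psi_i|\lesssim1,\quad |\nabla\psi_i|\lesssim N,\quad |\partial_t\psi_i|\lesssim1+N|V_i|,\quad \big|\nabla\psi_i-\nabla w_{\ell_0}(y)\varphi(X_i)\big|\lesssim1.
\]
Between removal times, use \eqref{weak} with $\Phi=\varphi-\sum_{i\in I}\psi_i$, which vanishes on all spheres.

Each sphere produces two boundary terms $\langle u,\psi_i\rangle=O(r^{3/2})$, at times $0$ and $t\wedge\tau_i$. Their sum is $O(r^{1/2})$. By \eqref{local},
\[
\sum_i\big(|\langle u,\partial_t\psi_i\rangle|+|\langle u\otimes u,\nabla\psi_i\rangle|\big)\lesssim r(1+\|\nabla u\|^2).
\]
The union of the $B_i^0$ has volume $O(r^2)$, so
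\[
\sum_i\langle\nabla u,\nabla\psi_i\rangle=-\frac1N\sum_ia_i^0\cdot\varphi(X_i)+O(r\|\nabla u\|).
\]
This proves \eqref{fluideq}. The integrand in \eqref{fluideq} is bounded in $L^2(0,T)$, which gives \eqref{timereg}.
\end{proof}

The same fields show that {\bf (H)} can be met for every solenoidal $u_0\in L^2$. Take $u^N(0)=\varphi-\sum_{i\in I(0)}\big(\psi_i-w_{\ell_0}(\cdot-X_i)V_i\big)$, with smooth $\varphi=\varphi_N$ converging slowly to $u_0$.

\subsection{Separation of most spheres}

\begin{proposition}\label{separation}
There is a random set $\cG\subset\{1,\dots,N\}$ with the following properties.
\begin{enumerate}
\item[(a)] With probability tending to one, $N-|\cG|\le CN/(\sigma_N\log N)$.
\item[(b)] On $\Omega_N$, each $i\in\cG$ has $\tau_i>T$ and $\zeta_i^1=T$. Moreover, for $t\le T$ and $s\ge\ell_1$,
\begin{equation}\label{count}
\#\{j\in I(t):|X_j(t)-X_i(t)|\le s\}\le1+CKNs^{3/2}.
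\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1.} We replace every trajectory by one with a square-integrable drift. The convective term $c_i^0$ is only controlled in $L^1_t$, so we average it over a time $r$. Put $C_i(t)=q_i^0(0)+\int_0^tc_i^0$ for $t\ge0$ and $C_i(t)=0$ for $t<0$. Let $\bar C_i(t)=N\int_{t-r}^tC_i$. If $n_i$ is the total variation of $C_i$, then $\sum_in_i^2\lesssim1$ by \eqref{fine}, and
\[
\int_0^T|\bar C_i'|^2\le Nn_i^2,\qquad \Big|\int_0^t(C_i-\bar C_i)\Big|\le rn_i.
\]
Let $\hat Z_i$ be the process of Lemma \ref{girsanov} with $D=0$ and the adapted drift $\beta_i=a_i^0+\bar C_i'$. By \eqref{balance}, for $t\le\zeta_i^0$,
\[
V_i-\hat V_i=C_i-\bar C_i-q_i^0+\sqrt{2\sigma_N}(W_i^h-W_i).
\]
Lemma \ref{remainders} therefore gives, on $\Omega_N$,
\begin{equation}\label{hat}
\sum_i\int_0^T|\beta_i|^2\lesssim N,\qquad \max_i\sup_{t\le\zeta_i^0}|X_i-\hat X_i|\lesssim r.
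\end{equation}
The lengths $L_i$ of the curves $\hat X_i$ on $[0,T]$ then satisfy $\frac1N\sum_iL_i\lesssim1$.

{\bf Step 2.} Define
\[
d_{ij}=\min_{t\le T}|\hat X_i-\hat X_j|,\qquad S_i=\frac1N\sum_{j\ne i}d_{ij}^{-3/2},\qquad \cG=\{i:S_i\le K\}.
\]
For $i\in\cG$ we have $d_{ij}\ge(KN)^{-2/3}\gg\ell_1$ for all $j\neq i$. At most $KN(2s)^{3/2}$ indices $j$ have $d_{ij}\le2s$. Together with \eqref{hat}, this proves (b).

{\bf Step 3.} We estimate the size of $\cG$ under the law $Q^{\otimes N}$ of independent free particles. The $s$-neighbourhood of a curve of length $L$ has volume $O(s^2(1+L))$ for $s\le1$. Under $Q$, the displacement $\hat X_i(t)-X_i(0)$ depends only on $V_i(0)$ and the noise. Also $f_0\le C\one_{|v|\le C}$. Integrating first in $X_i(0)$, we obtain
\[
Q^{\otimes N}(d_{ij}\le s\mid\hat Z_j)\lesssim s^2(1+L_j),\qquad\text{hence}\qquad \E_{Q^{\otimes N}}\big[d_{ij}^{-3/2}\mid\hat Z_j\big]\lesssim1+L_j.
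\]

Let $A\subset\cC^N$ be the set on which $\frac1N\sum_jL_j\le K^{1/2}$ and $S_i>K$ for at least $\delta N$ indices. Choose $J\subset\{1,\dots,N\}$ uniformly at random. If $S_i>K$, then by symmetry the event
\begin{equation}\label{half}
i\in J\quad\text{and}\quad\frac1N\sum_{j\notin J}d_{ij}^{-3/2}>\frac K2
\end{equation}
has probability at least $1/4$. So each point of $A$ admits a set $J$ for which \eqref{half} holds for at least $\delta N/4$ indices.

There are at most $4^N$ choices of $J$ and of these indices. Fix one, and condition on the paths outside $J$, which we may assume satisfy $\frac1N\sum_{j\notin J}L_j\le K^{1/2}$. The events \eqref{half} are then independent, and by Markov's inequality each has probability at most $CK^{-1/2}$. Thus
\[
Q^{\otimes N}(A)\le4^N(CK^{-1/2})^{\delta N/4}.
\]
By Lemma \ref{girsanov} and \eqref{hat},
\[
\Pp\big(\Omega_N\cap\{N-|\cG|\ge\delta N\}\big)\le e^{CN/\sigma_N}\,2^N(CK^{-1/2})^{\delta N/8}.
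\]
Since $\log K=\frac1{200}\log N$, this tends to zero for $\delta=C_1/(\sigma_N\log N)$ with $C_1$ large.
\end{proof}

\subsection{The drag law and a uniform law of large numbers}

Let $\tilde Z_i$ be the process of Lemma \ref{girsanov} with $D=0$ and $\beta_i=a_i^1$. For a field $b(t,x)$ put
\[
e_i^b=a_i^1-\gamma\big(b(t,\tilde X_i)-\tilde V_i\big).
\]

\begin{proposition}\label{drag}
There are a deterministic finite family $\cB_N$ of bounded Borel fields, Lipschitz in $x$, a random element $b_N\in\cB_N$, and a random set $\cG'\subset\cG$ such that:
\begin{enumerate}
\item[(a)] $\log|\cB_N|=o(N)$, and $\|b\|_{L^2_tH^1_x}\lesssim1$ for all $b\in\cB_N$;
\item[(b)] $|\cG'|/N\to1$ and $\|b_N-u^N\|_{L^2_{t,x}}\to0$ in probability;
\item[(c)] on $\Omega_N$, every $i\in\cG'$ satisfies
\[
\sup_{t\le T}\big(|R_i^0|+|R_i^1|+|Z_i-\tilde Z_i|\big)\lesssim N^{-1/4},\qquad \int_0^T|e_i^{b_N}|^2<N^{-1/400}.
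\]
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1.} On $\Omega_N$ the field $b=u_\lambda$ satisfies
\begin{equation}\label{class}
\begin{gathered}
\|b\|_{L^2_tH^1_x}\lesssim1,\qquad |b|\lesssim N^{3/100},\qquad |\nabla b|\lesssim N^{1/20},\\
|b(t,x)-b(s,x)|\lesssim N^{11/100}\big(|t-s|^{1/2}+r^{1/2}\big).
\end{gathered}
\end{equation}
The last bound is \eqref{timereg} applied to the Leray projection of $\chi_\lambda(x-\cdot)e$, whose $C^2$ norm is at most $C\|\chi_\lambda\|_{H^4}\lesssim\lambda^{-11/2}$.

Cut $[0,T]\times\T^3$ into cells of duration about $N^{-1/4}$ and side about $N^{-1/10}$. Record the value of $b$ at one point of each cell, with precision $N^{-1/50}$. This determines a field obeying \eqref{class} up to a uniform error $O(N^{-3/200})$. For each record that occurs among such fields, choose one of them, and let $\cB_N$ be the resulting family. Then $\log|\cB_N|\lesssim N^{11/20}\log N$. Let $b_N$ have the same record as $u_\lambda$, so that
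\begin{equation}\label{net}
\|b_N-u_\lambda\|_\infty\lesssim N^{-3/200}.
\end{equation}
Since $\|u-u_\lambda\|\lesssim\lambda\|\nabla u\|$, we get (a) and the second part of (b). Outside $\Omega_N$, choose $b_N$ arbitrarily and put $\cG'=\emptyset$.

{\bf Step 2.} For $\ell_1\le s\le s'\le2s$, Poincar\'e's inequality gives
\[
|u_s(X_i)-u_{s'}(X_i)|^2\lesssim s^{-1}\|\nabla u\|^2_{B(X_i,2s)}.
\]
By \eqref{count}, a point lies in at most $1+CKNs^{3/2}$ of these balls with $i\in\cG$. Hence
\[
\frac1N\sum_{i\in\cG}|u_s(X_i)-u_{s'}(X_i)|^2\lesssim\Big(\frac1{Ns}+Ks^{1/2}\Big)\|\nabla u\|^2.
\]
Sum the square roots over dyadic scales from $\ell_1$ to $\lambda$, and add \eqref{st2} at scale $\ell_1$. We obtain
\begin{equation}\label{law}
\frac1N\sum_{i\in\cG}\int_0^T\big|a_i^1-\gamma(u_\lambda(X_i)-V_i)\big|^2\lesssim\frac1{N\ell_1}+K\lambda^{1/2}\lesssim N^{-1/200}.
\end{equation}

{\bf Step 3.} Discard the $i\in\cG$ with $\sup_t(|R_i^0|+|R_i^1|)>N^{-1/4}$. By Lemma \ref{remainders} there are $O(N^{11/12})$ of them. The others satisfy $|Z_i-\tilde Z_i|\lesssim N^{-1/4}$, because $V_i-\tilde V_i=R_i^1$. By \eqref{class}, \eqref{net} and \eqref{law}, the sum of $\int_0^T|e_i^{b_N}|^2$ over these indices is $O(N^{1-1/200})$. Discarding $O(N^{1-1/400})$ more indices leaves a set $\cG'$ satisfying (c). Proposition \ref{separation}(a) completes (b).
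\end{proof}

The field $b_N$ depends on all the spheres and is not adapted. The size of $\cB_N$ nevertheless lets us treat it as given.

\begin{proposition}\label{LLN}
For each $N$ and $b\in\cB_N$ let $\Psi_b:\cC\to[-1,1]$ be a deterministic Borel function. Then
\[
\frac1N\sum_{i\in\cG'}\Psi_{b_N}(\tilde Z_i)-\int\Psi_{b_N}\dd Q_N^{b_N}\longrightarrow0\quad\text{in probability}.
\]
\end{proposition}

\begin{proof}
Fix $b\in\cB_N$, so that $e_i^b$ is adapted. Let $\theta_i$ be the time at which $\int_0^t|e_i^b|^2$ reaches $N^{-1/400}$. Let $Z_i^b$ be the process of Lemma \ref{girsanov} with $D=\gamma(b-v)$ and $\beta_i=e_i^b\one_{t\le\theta_i}$. By uniqueness, $Z_i^b=\tilde Z_i$ up to time $\theta_i$.

The condition on the drifts in Lemma \ref{girsanov} always holds with $\Theta=N^{1-1/400}/\sigma_N=o(N)$. Hoeffding's inequality under $(Q_N^b)^{\otimes N}$ therefore gives
\[
\Pp\Big(\Big|\frac1N\sum_{i=1}^N\Psi_b(Z_i^b)-\int\Psi_b\dd Q_N^b\Big|>\delta\Big)\le\sqrt2\,e^{\Theta/4-N\delta^2/4}.
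\]
The sum of these bounds over $b\in\cB_N$ tends to zero. By Proposition \ref{drag}(c), $Z_i^{b_N}=\tilde Z_i$ on $[0,T]$ for $i\in\cG'$. The other indices contribute $o(1)$.
\end{proof}

\section{Convergence and weak--strong uniqueness}\label{sec4}

Part (i) of Theorem \ref{main} is contained in Proposition \ref{separation}.

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Realize all the systems on one probability space. Let $\mathcal T_k$ be the projection of $\R^3$ onto the ball of radius $k$. We apply Proposition \ref{LLN}, after normalization, to two countable collections of functionals. The first is a convergence-determining set in $C_b(\cC)$. The second consists of
\begin{equation}\label{functional}
\Psi_b(X,V)=\int_0^T\psi(t,X,V)\cdot\mathcal T_k\big(\gamma(b(t,X)-V)\big)\dd t,
\end{equation}
where $k\in\mathbb N$ and $\psi$ runs over a countable dense subset of $C_c([0,T]\times\T^3\times\R^3;\R^3)$.

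Every subsequence has a further subsequence along which, almost surely, $\Omega_N$ eventually holds and all these convergences take place. We may include those in {\bf (H)}, \eqref{energy2} and Proposition \ref{drag}(b). Fix such an outcome. It suffices to show that every subsequence of the resulting deterministic sequence has a limit point in $\cS$.

{\bf Step 1. Compactness and the kinetic equation.} By \eqref{energy2} and \eqref{timereg}, along a subsequence each Fourier coefficient of $u^N$ converges uniformly in time. The bound in $L^2_tH^1_x$ controls the high modes. Hence there is $u\in C_w([0,T];L^2)\cap L^2_tH^1_x$ with $u(0)=u_0$ such that
\[
u^N\to u,\quad b_N\to u\quad\text{in }L^2_{t,x},\qquad u^N(t)\rightharpoonup u(t)\quad\text{for all }t.
\]

By Lemma \ref{bounded} we may assume that $Q_N^{b_N}$ converges weakly to a law $Q_\infty$ on $\cC$. The time marginals $f^N_t$ of $Q_N^{b_N}$ are bounded by $e^{3\gamma t}\|f_0\|_\infty$, although the Lipschitz constant of $b_N$ may diverge and $\sigma_N$ may vanish. So the marginals $f_t$ of $Q_\infty$ obey the same bound, and $f^N\rightharpoonup f$ weakly-$*$. The function $f^N$ solves the kinetic equation with field $b_N$ and diffusion $\sigma_N$. The strong convergence of $b_N$ shows that $f$ solves the first equation of \eqref{VNS}.

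The first collection of functionals gives $\frac1N\sum_{i\in\cG'}\delta_{\tilde Z_i}\to Q_\infty$ weakly on $\cC$. Weak convergence on $\cC$ implies uniform convergence of the marginals in $d_{\rm BL}$. By Proposition \ref{drag},
\[
\sup_{t\le T}d_{\rm BL}(\mu_t^N,f_t)\to0.
\]

{\bf Step 2. The force.} Consider the vector measures $\nu^N=\frac1N\sum_{i\in\cG'}a_i^1(t)\,\delta_{\tilde Z_i(t)}\dd t$. They are bounded and tight, by Lemma \ref{remainders} and Step 1. We claim that
\begin{equation}\label{force}
\nu^N\to\gamma(u-v)f\quad\text{weakly}.
\end{equation}
By Proposition \ref{drag}(c) we may replace $a_i^1$ by $G_i=\gamma(b_N(\tilde X_i)-\tilde V_i)$. This drift is bounded in mean square, both on average over $\cG'$ and, by Lemma \ref{bounded}, under $Q_N^{b_N}$. Since $|G-\mathcal T_kG|\le|G|^2/k$, the functionals \eqref{functional} give
\[
\int\psi\cdot\dd\nu^N-\gamma\int\psi\cdot(b_N-v)f^N\to0.
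\]
The second term converges to $\gamma\int\psi\cdot(u-v)f$, which proves \eqref{force}.

Now consider the force term in \eqref{fluideq}. The indices outside $\cG'$ contribute $o(1)$, by the Cauchy--Schwarz inequality and Lemma \ref{remainders}. For $i\in\cG'$ we have $\int_0^t(a_i^0-a_i^1)=R_i^1-R_i^0$. Integration by parts gives
\[
\Big|\int_0^T(a_i^0-a_i^1)\cdot\varphi(t,X_i)\dd t\Big|\lesssim N^{-1/4}\|\varphi\|_{C^1}\Big(1+\int_0^T|V_i|\Big).
\]
Thus, after replacing $X_i$ by $\tilde X_i$, the force term is $-\int\varphi\cdot\dd\nu^N+o(1)$. By \eqref{force}, the limit of \eqref{fluideq} is the second equation of \eqref{VNS}.

{\bf Step 3. The energy inequality.} Let $O_N(t)=\bigcup_{i\in\cG'}B_i^1$. Its volume is $O(N\ell_1^3)=o(1)$, so $\one_{O_N^c}\nabla u^N\rightharpoonup\nabla u$ in $L^2_{t,x}$. By \eqref{st1},
\[
\|\nabla u^N\|^2\ge\|\nabla u^N\|^2_{O_N^c}+\frac1{\gamma+o(1)}\,\frac1N\sum_{i\in\cG'}|a_i^1|^2.
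\]
Use $|a|^2\ge2a\cdot\psi-|\psi|^2$ with continuous $\psi$ compactly supported in $(0,t)\times\T^3\times\R^3$. Passing to the limit by \eqref{force} and optimizing in $\psi$ gives
\[
\liminf_N\int_0^t\|\nabla u^N\|^2\ge\int_0^t\Big(\|\nabla u\|^2+\gamma\int|u-v|^2f\Big).
\]
The two kinetic energies are weakly lower semicontinuous. Hence \eqref{energy2} implies \eqref{limenergy}, and $(f,u)\in\cS$.
\end{proof}

For the last part we compare trajectories by means of a maximal function, as in the two-dimensional uniqueness proof of \cite{HMMM}. The conditional form of Lemma \ref{bounded} compensates for the unbounded velocities.

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Let $(f,u)\in\cS$.

{\bf Step 1. Trajectories.} The kinetic equation with field $u$ has at most one bounded solution with data $f_0$ and $\int(1+|u|+|v|)|f|<\infty$. Indeed, $F=(v,\gamma(u-v))$ belongs to $L^1_tW^{1,1}_{\rm loc}$ and has constant divergence. By the commutator lemma of \cite{DL}, mollifying a bounded solution in $(x,v)$ produces an error that tends to zero in $L^1_{\rm loc}$. So the difference $g$ of two solutions satisfies $\partial_t|g|+\dv(F|g|)\le\sigma\Delta_v|g|$. Integrating against cutoffs gives $g=0$.

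Solve \eqref{sde} with $b=u_\eps$ and $\sigma'=\sigma$. By Lemma \ref{bounded}, the solutions together with $W$ converge in law along a sequence $\eps\to0$ to a pair $(Z,W)$, which inherits the bounds of that lemma. The spatial densities are bounded in $L^2$, and $u_\eps\to u$ in $L^2_{t,x}$. Hence $Z$ satisfies the integral form of \eqref{sde} with $b=u$. By uniqueness, $Z(t)$ has density $f_t$.

Let $\bar Z$ solve \eqref{sde} with $b=\bar u$ and the same $Z(0)$ and $W$. Then $\bar Z(t)$ has density $\bar f_t$. Put
\[
Y=1+\Big|\sqrt{2\sigma}\int_0^te^{-\gamma(t-s)}\dd W\Big|.
\]
This variable depends only on $W$, has bounded moments, and $|\bar V|\le CY$. From here on, constants may depend on $\bar u$. Write $\delta V=V-\bar V$, $\delta X=\int_0^t\delta V$ and $\delta u=u-\bar u$. Let $H$ be the event $|\delta V|\le Y$, on which $|V|\le CY$. The conditional density bound gives, for every $g\in L^2(\T^3)$,
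\begin{equation}\label{cond}
\E\big[Y^2g(X)^2\one_H\big]+\E\big[Y^2g(\bar X)^2\big]\le C\|g\|^2.
\end{equation}

{\bf Step 2. The relative energy.} Put $\mathfrak F=\gamma\int(v-u)f\dd v$, and define $\bar{\mathfrak F}$ likewise. Both lie in $L^2_tL^{6/5}_x$. Testing the kinetic equation with $|v|^2/2$, using cutoffs, and subtracting from \eqref{limenergy} gives
\[
\frac12\|u(t)\|^2+\int_0^t\|\nabla u\|^2\le\frac12\|u_0\|^2+\int_0^t\langle\mathfrak F,u\rangle.
\]
The Lipschitz field $\bar u$ satisfies the energy equality and is an admissible test field. Serrin's computation \cite{Ser} therefore yields
\begin{equation}\label{serrin}
\frac12\|\delta u(t)\|^2+\int_0^t\|\nabla\delta u\|^2\le\int_0^t\big(C\|\delta u\|^2+\langle\mathfrak F-\bar{\mathfrak F},\delta u\rangle\big).
\end{equation}

Let $q=\E(|\delta X|^2+|\delta V|^2)$ and $\mathcal D=\E|\delta u(X)|^2$. Since $u(X)-\bar u(\bar X)=\delta u(X)+O(|\delta X|)$,
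\begin{equation}\label{q}
q'\le Cq+Cq^{1/2}\mathcal D^{1/2}.
\end{equation}
For the same reason,
\begin{align*}
\gamma^{-1}\langle\mathfrak F-\bar{\mathfrak F},\delta u\rangle
&=\E\big[(\delta V-u(X)+\bar u(\bar X))\cdot\delta u(X)\big]\\
&\qquad+\E\big[(\bar V-\bar u(\bar X))\cdot(\delta u(X)-\delta u(\bar X))\big]\\
&\le-\mathcal D+Cq^{1/2}\mathcal D^{1/2}+C\,\E\big[Y|\delta u(X)-\delta u(\bar X)|\big].
\end{align*}
Let $g$ be the Hardy--Littlewood maximal function of $|\nabla\delta u|$. Then $\|g\|\le C\|\nabla\delta u\|$, and $|\delta u(x)-\delta u(y)|\le C|x-y|(g(x)+g(y))$ for $x,y$ outside a null set. By \eqref{cond}, the part of the last expectation on $H$ is at most $Cq^{1/2}\|\nabla\delta u\|$. On $H^c$ we have $Y\le|\delta V|$, so that part is at most $Cq^{1/2}(\mathcal D^{1/2}+\|\delta u\|)$.

Add \eqref{serrin} to the integral of \eqref{q}, and absorb $\mathcal D$ and $\|\nabla\delta u\|^2$ by Young's inequality. This gives
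\[
\|\delta u(t)\|^2+q(t)\le C\int_0^t\big(\|\delta u\|^2+q\big).
\]
Gr\"onwall's lemma shows that $(f,u)=(\bar f,\bar u)$. Part (ii) now gives convergence in probability. The joint law of $k$ spheres with random labels is $\E(\mu_t^N)^{\otimes k}+o(1)$, so it converges to $\bar f_t^{\otimes k}$.
\end{proof}

\end{document}
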